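\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Blow-up for the defocusing Beam equation]
{Blow-up for the defocusing Beam equation in dimensions five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the defocusing Beam equation $u_{tt}+\Delta^2u+mu+\lambda|u|^{p-1}u=0$ has real solutions which start from smooth compactly supported data and blow up in finite time, in every dimension $n\ge5$ and for all large $p$. The range of dimensions is optimal, and the energy can be arbitrarily small. The difficulty is to find a self-similar profile which does not oscillate at infinity. We obtain it by cancelling the oscillation of a linear self-similar solution against the one emitted by a thin nonlinear layer. The proof uses no numerical computation.
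\end{abstract}

\maketitle

This paper is about the breakdown of global regularity for the defocusing Beam equation
\begin{equation}\label{Beam}
\partial_t^2u+\Delta^2u+mu+\lambda|u|^{p-1}u=0,
\end{equation}
where $u$ is a real function of $t\in\mathbb R$ and $x\in\mathbb R^n$, $m\ge0$ and $\lambda>0$. The conserved energy
\begin{equation*}
E(u)=\frac12\int_{\mathbb R^n}\left(u_t^2+(\Delta u)^2+mu^2\right)dx+\frac{\lambda}{p+1}\int_{\mathbb R^n}|u|^{p+1}dx
\end{equation*}
is positive, and the large data results available for \eqref{Beam} say that solutions are global and disperse. For $m>0$, Levandosky \cite{Lev} proved scattering for small data, and Levandosky and Strauss \cite{LevStr} conjectured it for all data when $p>1+8/n$ is energy-subcritical. Pausader proved this conjecture for $n\ge5$ and $p<(n+4)/(n-4)$ in \cite{Pau1}, and then for $2\le n\le4$ in \cite{Pau2}. The case $n=1$ is the subject of a preprint of Miao and Wu \cite{MiaWu}.

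The theorem of \cite{Pau2} has no upper bound on $p$. When $n\ge5$, large powers are energy-supercritical and, as far as we know, it has remained open in every such dimension whether smooth solutions exist globally. We show that they need not, and that this happens as soon as $n=5$.

\begin{theorem}\label{MainThm}
Let $n\ge5$. There exists $p_0=p_0(n)$ such that the following holds for all real $p\ge p_0$, $m\ge0$ and $\lambda>0$. There are a smooth positive radial function $\mathcal U$ on $\mathbb R^n$ and constants $C,\gamma>0$ such that, for every sufficiently small $T>0$, equation \eqref{Beam} has a classical solution
$$u\in C([0,T),H^{n+2})\cap C^1([0,T),H^n),\qquad u(0),\,u_t(0)\in C^\infty_c(\mathbb R^n),$$
which satisfies
\begin{equation}\label{Rate}
\sup_{x\in\mathbb R^n}\left|(T-t)^{\frac2{p-1}}u(t,x)-\mathcal U\Big(\frac{x}{\sqrt{T-t}}\Big)\right|\le C\Big(1-\frac tT\Big)^\gamma.
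\end{equation}
In particular, $u(t,0)\to+\infty$ as $t\to T$. The energy of $u$ and the diameter of the support of its initial data tend to $0$ with $T$. If $p$ is an odd integer, then $u$ is $C^\infty$ on $[0,T)\times\mathbb R^n$.
\end{theorem}

The assumption $n\ge5$ is necessary, since for $n\le4$ the estimate \eqref{Rate} would make the potential energy unbounded. Together with \cite{Pau2}, Theorem \ref{MainThm} gives a dichotomy for $m>0$ and large powers: all solutions scatter if $2\le n\le4$, while blow-up occurs at arbitrarily small energy if $n\ge5$. We also prove that the number of different profiles $\mathcal U$ tends to infinity with $p$, see Theorem \ref{Thm2}, and that each of them is stable up to finitely many directions, without symmetry assumption, see Proposition \ref{Stability}. Our argument gives neither a value for $p_0$ nor the number of unstable directions, and the supercritical exponents below $p_0$ are left open.

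\medskip

Singularities for defocusing equations of second order were found only recently. Tao \cite{Tao} constructed them for specially designed wave systems. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} treated the Schr\"odinger equation by means of imploding solutions of the Euler equations, and this approach was adapted to the complex wave equation by Shao, Wei and Zhang \cite{SWZ1} and Buckmaster and Chen \cite{BucChe}. Blow-up at the self-similar rate for the Schr\"odinger equation was obtained by Buck, Carballeira, G\'omez-Serrano and Shi \cite{BCGS} for three pairs $(n,p)$, with computer assistance, and in the preprint \cite{OAI} for $n=12$ and large odd powers. For the real wave equation, we refer to Cadiot, Ionescu and Palasek \cite{CIP} and to Shao, Wei and Zhang \cite{SWZ2}.

The idea of using $1/(p-1)$ as a small parameter, and of carrying a topological matching argument from $p=\infty$ to finite $p$, appears in \cite{OAI}. There the limiting profile has a core of constant modulus and a rotating phase, and the matching is checked in one dimension by exact arithmetic. Solutions of \eqref{Beam} have no phase, and our limit problem and mechanism are different.

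\medskip

Let us describe the mechanism. We look for a solution $|t|^{-2/(p-1)}U(y)$, $y=|x|^2/(4|t|)$, of the equation with $m=0$. The profiles which are smooth at the origin form a two-parameter family. In general they contain a multiple of $e^{\pm iy}$ at infinity. This is a wave which comes from far away and focuses at $t=0$, so that the singularity is already encoded in the data. We need its complex amplitude to vanish.

As $p\to\infty$, the nonlinearity becomes an exponential and acts as a wall. We consider profiles which are essentially linear, except in a layer of width $1/\nu$ around a large value $y=z$, where they bounce off this wall. The linear solution enclosed by the layer carries an oscillation of relative size $z^{2-n/2}$, which is small exactly when $n>4$. The layer emits an oscillation of its own, whose phase turns with $z$ and whose size is smaller than any power of $\nu$. Such effects beyond all orders are familiar from Pomeau, Ramani and Grammaticos \cite{PRG} and Amick and McLeod \cite{AmiMcL}. We choose $\nu$ and $z$ so that the two oscillations cancel. To do so, we do not need the asymptotics of the emitted wave. We only show that it does not vanish identically, and we use analyticity to prove that it varies slowly up to the first value of $\nu$ at which it has the required size.

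The passage from the profile to compactly supported data rests on the fact that the linearized flow is a compact perturbation of a contraction. This scheme is known from Donninger and Sch\"orkhuber \cite{DonSch}, Collot, Rapha\"el and Szeftel \cite{CRS}, \cite{MRRS} and Kim \cite{Kim}. We use a discrete version of it, in the spirit of Bricmont, Kupiainen and Lin \cite{BKL}.

Section \ref{Not} contains the notations and some general tools. In Section \ref{Prof}, we analyze the profile equation near the origin, near infinity and in the layer. In Section \ref{Proofs}, we match these pieces and prove Theorems \ref{MainThm} and \ref{Thm2}. The appendix shows that the layer does emit a wave.

\section{Notations and preliminary results}\label{Not}

The notations $A\lesssim B$ and $A=O(B)$ mean that $|A|\le CB$, where $C$ depends only on $n$ and on the parameters shown as subscripts. We set $\langle\zeta\rangle=1+|\zeta|$. Complex powers are principal ones, and $\bar u=(u,u_t)$ when $u$ is a function of $(t,x)$. Multiplying $u$ by a constant, we assume from now on that $\lambda=1$.

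We use three classical results. The first is the Poincar\'e--Miranda theorem \cite{Mir}: a continuous map from a product of $k$ compact intervals to $\mathbb R^k$ has a zero if, for each $j$, its $j$-th component is positive on one of the two faces where the $j$-th variable is extremal, and negative on the other one.

The second consists of the Moser estimates, see \cite[Chapter 13]{Tay}: for an integer $k\ge1$ and $H\in C^k(\mathbb R)$,
\begin{equation}\label{Moser}
\begin{split}
\|\nabla^k(fg)\|_{L^2}&\lesssim_k\|f\|_{L^\infty}\|\nabla^kg\|_{L^2}+\|g\|_{L^\infty}\|\nabla^kf\|_{L^2},\\
\|\nabla^kH(f)\|_{L^2}&\lesssim_{k,H,M}\|\nabla^kf\|_{L^2}\qquad\text{if }\|f\|_{L^\infty}\le M.
\end{split}
\end{equation}

The third concerns an operator on a Banach space which is the sum of a compact operator and of an operator of norm at most $r$. Its spectrum outside the closed disc of radius $r$ consists of isolated eigenvalues with spectral projections of finite rank, see \cite[Chapter IV]{Kat}.

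\medskip

The layer will be described by an equation of the form
\begin{equation}\label{Volt}
\omega(\zeta)=g(\zeta)-\int_{-\infty}^\zeta G(\zeta,s)e^{\omega(s)}ds,\qquad\zeta\in\mathbb R.
\end{equation}
We let $\mathcal Y$ and $\mathcal K$ be the Banach spaces of complex Borel functions with norms
$$\|g\|_{\mathcal Y}=\sup_\zeta\frac{|g(\zeta)|}{\langle\zeta\rangle},\qquad\|G\|_{\mathcal K}=\sup_{s\le\zeta}\frac{|G(\zeta,s)|}{\langle\zeta\rangle\langle s\rangle^2}.$$

\begin{lemma}\label{VoltLem}
Let $(\omega_*,g_*,G_*)\in\mathcal Y\times\mathcal Y\times\mathcal K$ be real and satisfy \eqref{Volt}. Assume that $\omega_*(\zeta)\le C-c|\zeta|$ for some $C,c>0$. Then, on a ball centered at $(g_*,G_*)$, there is a holomorphic and Lipschitz map $(g,G)\mapsto\omega[g,G]\in\mathcal Y$ such that $\omega[g,G]$ solves \eqref{Volt}, $\omega[g_*,G_*]=\omega_*$ and $\|\omega[g,G]-\omega_*\|_{\mathcal Y}\le c/2$. It is real when $g$ and $G$ are real.
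\end{lemma}

\begin{proof}
The difference of the two sides of \eqref{Volt} is a holomorphic $\mathcal Y$-valued function of $(\omega,g,G)$ on the set $\|\omega-\omega_*\|_{\mathcal Y}<c$. Its derivative in $\omega$ at the base point is $I+\mathcal V$, where
$$\frac{|\mathcal Vh(\zeta)|}{\langle\zeta\rangle}\le\int_{-\infty}^\zeta\varphi(s)\frac{|h(s)|}{\langle s\rangle}ds,\qquad\varphi(s)=\|G_*\|_{\mathcal K}\langle s\rangle^3e^{\omega_*(s)}.$$
Hence $\|\mathcal V^j\|\le\|\varphi\|_{L^1}^j/j!$, so that $I+\mathcal V$ is invertible and the implicit function theorem applies. The last assertion follows from local uniqueness and complex conjugation.
\end{proof}

The kernels we have in mind are
\begin{equation*}
G_0(\zeta,s)=\zeta-s,\qquad G_\nu(\zeta,s)=\zeta-s-\nu\sin\frac{\zeta-s}\nu\quad(\nu>0).
\end{equation*}
The function $\Omega_0(\zeta)=\zeta-2\log(1+e^\zeta/2)$ satisfies $\Omega_0''=-e^{\Omega_0}$, and it solves \eqref{Volt} with $g(\zeta)=\zeta$ and $G=G_0$. We record that
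\begin{equation}\label{Omega0}
\Omega_0(\zeta)\le2\log2-|\zeta|,\qquad\int_{\mathbb R}e^{\Omega_0}d\zeta=2.
\end{equation}

We also need an interpolation inequality.

\begin{lemma}\label{Interp}
Let $I$ be a real interval of length at least $r>0$, and let $F$ be holomorphic and bounded by $M\ge1$ in the complex $r$-neighborhood of $I$. If $|F|\le2$ on $I$, then $|F'|\lesssim_Nr^{-1}M^{1/N}$ on $I$ for every integer $N\ge2$.
\end{lemma}

\begin{proof}
Cauchy's estimate gives $|F^{(N)}|\le N!Mr^{-N}$ on $I$. By Taylor's formula and the equivalence of norms on polynomials of degree less than $N$, we have
$h\sup|F'|\lesssim_N\sup|F|+h^N\sup|F^{(N)}|$
on any subinterval of length $h$. It remains to take $h=rM^{-1/N}$.
\end{proof}

\section{Asymptotic results for the profile equation}\label{Prof}

We set
$$q=\frac n2>2,\qquad b=\frac2{p-1},\qquad D=y\partial_y,\qquad L=y\partial_y^2+q\partial_y.$$
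For $t<0$ and $y=|x|^2/(4|t|)$, the Laplacian acts on radial functions as $|t|^{-1}L$. Therefore a positive function
\begin{equation}\label{ustar}
u_*(t,x)=|t|^{-b}U\Big(\frac{|x|^2}{4|t|}\Big),\qquad t<0,
\end{equation}
solves \eqref{Beam} with $m=0$ if and only if
\begin{equation}\label{ODE}
L^2U+(D+b)(D+b+1)U+U^p=0.
\end{equation}
The main step towards Theorem \ref{MainThm} is the following statement.

\begin{theorem}\label{Thm2}
Let $n\ge5$ and $N\ge1$. For all sufficiently large $p$, equation \eqref{ODE} has at least $N$ distinct positive solutions $U\in C^\infty([0,\infty))$ such that
\begin{equation}\label{Symbol}
|U^{(j)}(y)|\lesssim_{U,j}\langle y\rangle^{-b-j}\qquad\text{for all }j\ge0.
\end{equation}
\end{theorem}

This section prepares its proof, which ends in Section \ref{Proofs}. Writing
\begin{equation}\label{Uw}
U=(b/2)^{b/2}\left(1+bw/2\right),
\end{equation}
we transform \eqref{ODE} into
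\begin{equation}\label{wODE}
L^2w+(D+b)(D+b+1)w+2(b+1)+f_b(w)=0,
\end{equation}
where $f_b(w)=(1+bw/2)^{1+2/b}$. We allow the value $b=0$, with $f_0(w)=e^w$. Then $f_b(w)$ is jointly holomorphic in the region $|bw|<2$.

We now introduce coordinates which isolate the oscillating part of $w$. For $k>0$ and $\Re y\ge0$, let
$$Q_k(y)=i\int_0^\infty e^{-s}(y-is)^kds.$$
This function is continuous, it is holomorphic for $\Re y>0$, and
\begin{equation}\label{Qk}
Q_k'=iQ_k+y^k,\qquad Q_k(0)\ne0,\qquad Q_k(y)=iy^k\left(1+O_k(|y|^{-1})\right)\ \text{ if }\Re y\ge1.
\end{equation}
Given a function $w$, we set $V=y^qw'$ and
\begin{equation}\label{DefYA}
Y=y^{2-q}(V''+V)+2y,\qquad A=e^{-iy}\left(V'+iV-Q_{q-2}Y+2Q_{q-1}\right).
\end{equation}
If $w$ is real and $y>0$, then
\begin{equation}\label{wprime}
w'=y^{-q}\Im\left(Q_{q-2}Y-2Q_{q-1}+Ae^{iy}\right),
\end{equation}
and the value of $(w,Y,A)\in\mathbb R^2\times\mathbb C$ at $y$ determines that of $(w,w',w'',w''')$. Since
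\begin{equation*}
\begin{split}
Y&=y^2w'''+2qyw''+q(q-1)w'+y^2w'+2y,\\
L^2&=y^2\partial_y^4+2(q+1)y\partial_y^3+q(q+1)\partial_y^2,
\end{split}
\end{equation*}
we have $Y'=L^2w+D(D+1)w+2$. Besides, \eqref{Qk} gives $A'=-e^{-iy}Q_{q-2}Y'$. Consequently, the solutions of \eqref{wODE} with $b=0$ satisfy
\begin{equation}\label{System}
Y'=-e^w,\qquad A'=e^{-iy}Q_{q-2}e^w.
\end{equation}

\medskip

We start with the solutions which are regular at the origin. Given real numbers $w_0$ and $K$, we consider the initial conditions
\begin{equation}\label{Init}
w(0)=w_0,\qquad q(q-1)w'(0)=K.
\end{equation}
They imply that $Y(0)=K$ and $A(0)=A_0$, where
\begin{equation}\label{A0}
A_0=-KQ_{q-2}(0)+2Q_{q-1}(0).
\end{equation}
We also define the linear solution $w_L$ by
\begin{equation}\label{wL}
w_L(0)=w_0,\qquad w_L'(y)=y^{-q}\int_0^y\sin(y-s)s^{q-2}(K-2s)ds.
\end{equation}
For $w_L$, the quantities $Y$ and $A$ are constant and equal to $K$ and $A_0$.

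\begin{lemma}\label{Interior}
Let $y_1>0$ and let $(w_0,K)$ range over a compact set. For $b\ge0$ small enough, \eqref{wODE} and \eqref{Init} have a smooth real solution on $[0,y_1]$ such that $|bw|\le1$, which depends continuously on $(b,w_0,K)$ in $C^3([0,y_1])$. When $b=0$,
\begin{equation}\label{Compare}
0\le w_L(y)-w(y)\lesssim y\int_0^ye^{w}ds.
\end{equation}
Moreover, if $K\ge0$, there are constants $c,C>0$ depending only on $n$ such that
\begin{equation}\label{Mono}
w_L'(y)\ge cK\langle y\rangle^{-2}-C\langle y\rangle^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
We work first in the Banach algebra of power series $\sum\alpha_jy^j$ with norm $\sum|\alpha_j|\delta^j$. We define a right inverse of $L^2$ by
$$L^{-2}y^j=\frac{y^{j+2}}{(j+1)(j+2)(j+q)(j+q+1)}.$$
Both $L^{-2}$ and $L^{-2}(D+b)(D+b+1)$ have norm $O(\delta^2)$, and $L^2$ annihilates affine functions. For $\delta$ and $b$ small, the contraction principle gives a solution on $[0,\delta]$, continuous with respect to the parameters.

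Let now $b=0$. Since $V(0)=V'(0)=0$, the formula for $w_L'$ in \eqref{wL} holds for $w'$ if we replace $K$ by $Y(s)$. We use the identity
\begin{equation}\label{OneMinusCos}
\int_0^y\sin(y-s)h(s)ds=\int_0^y(1-\cos(y-s))h'(s)ds,\qquad\text{valid if }h(0)=0.
\end{equation}
By \eqref{System}, the function $h(s)=s^{q-2}(K-Y(s))=s^{q-2}\int_0^se^w$ is nondecreasing. Hence $w_L'-w'\ge0$. The bound $|\sin(y-s)|\le y$ gives $w_L'-w'\lesssim\int_0^ye^w$, and \eqref{Compare} follows. In particular $e^w$ is locally bounded, and the solution is global. As \eqref{wODE} is a regular equation on $[\delta/2,y_1]$, the assertion for small $b$ follows by continuous dependence.

Finally, we apply \eqref{OneMinusCos} to $h=s^{q-2}$. Since $q>2$, the result is positive for $y>0$, and it is comparable to $y^q$ for small $y$ and to $y^{q-2}$ for large $y$. For $h=s^{q-1}$, the result is $O(y^q\langle y\rangle^{-1})$. This proves \eqref{Mono}.
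\end{proof}

From now on, $R$ is a large parameter and
$$y_1=5R.$$
A quantity is called \emph{negligible} if it is $O_N(R^{-N})$ for every $N$, and $o(1)$ refers to the limit $R\to\infty$. Both are meant uniformly in the other parameters.

We turn to the solutions which do not oscillate at infinity. Let
$$\Pi=\{\Re y>4R\},\qquad\mathcal C=\Big\{(c_0,c_1):\ |c_0|\le R,\ \ 0\le c_1\le R^2,\ \ c_0+\frac{c_1}{4R}\le-\sqrt R\Big\}.$$

\begin{lemma}\label{Exterior}
Let $R$ be large, and let $b\ge0$ be small enough depending on $R$. For $(c_0,c_1)\in\mathcal C$, there is a holomorphic function $v$ on $\Pi$, real on the real axis and bounded by $2R$, such that
\begin{equation}\label{wv}
w=\frac2b(y^{-b}-1)+y^{-b}v\qquad(w=-2\log y+v\ \text{ if }b=0)
\end{equation}
solves \eqref{wODE} on $(4R,\infty)$. It depends continuously on $(b,c_0,c_1)$ in $L^\infty(\Pi)$. When $b=0$, the quantities $A(y_1)$ and $Y(y_1)+c_1$ are negligible, and
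\begin{equation}\label{ExtValue}
w(y_1)=-2\log y_1+c_0+c_1/y_1+O(R^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
The relation \eqref{wv} means that $1+bw/2=y^{-b}(1+bv/2)$. Thus \eqref{wODE} becomes
\begin{equation}\label{vODE}
M_bv+y^{-2}(\gamma_b+f_b(v))=0,\qquad M_b=\partial_yy^2\partial_y+y^bL^2y^{-b},
\end{equation}
where $\gamma_b=2(b+1)(q-b-1)(q-b-2)$. By homogeneity, there are polynomials $\pi_j$ such that
\begin{equation}\label{Mb}
M_b=(1+\partial_y^2)\partial_yy^2\partial_y+\sum_{j=0}^3\pi_j(b)y^{j-2}\partial_y^j.
\end{equation}
Let $\mathcal H$ be the space of holomorphic functions on $\Pi$ with norm $\|g\|=\sup|y^2g(y)|$. For $g\in\mathcal H$, we define $h$ and $\rho=Jg$ by
\begin{equation*}
\begin{split}
h(y)&=\frac12\int_{\mathbb R}e^{-|s|}g(y+is)ds,\\
\rho'(y)&=-y^{-2}\int_0^\infty h(y+s)ds,\qquad\rho(y)=-\int_0^\infty\rho'(y+s)ds.
\end{split}
\end{equation*}
Then $h+h''=g$ and $(y^2\rho')'=h$. From $|y|\le\langle s\rangle|y+is|$ and one integration by parts, we get $\|h\|+\|h'\|\lesssim\|g\|$. It follows that
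$$|y|^2|\rho|+|y|^3|\rho'|+|y|^4|\rho''|+|y|^4|\rho'''|\lesssim\|g\|.$$
By \eqref{Mb}, $M_bJ=I+O(R^{-1})$ on $\mathcal H$. Hence $J_b=J(M_bJ)^{-1}$ is a right inverse of $M_b$, of norm $O(1)$ and continuous in $b\in[0,1]$.

We look for $v=c_0+c_1/y+\rho$, where
\begin{equation}\label{FixedPt}
\rho=-J_b\left[M_b(c_0+c_1/y)+y^{-2}(\gamma_b+f_b(v))\right],\qquad\|\rho\|\le R^2.
\end{equation}
On this ball, $v$ takes its values in the compact convex set $\{|v|\le2R,\ \Re v\le1-\sqrt R\}$, where $|f_b|+|f_b'|\le1$ if $b$ is small. Since $\partial_yy^2\partial_y$ annihilates $1$ and $1/y$, we have $\|M_b(c_0+c_1/y)\|\lesssim R$. Thus the right-hand side of \eqref{FixedPt} has norm $O(R)$ and Lipschitz constant $O(R^{-2})$. We obtain a fixed point with $\|\rho\|\lesssim R$, continuous in the parameters. It is real on the real axis because all our operations commute with $g\mapsto\overline{g(\bar y)}$. This also proves \eqref{ExtValue}.

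Let $b=0$. The functions in \eqref{DefYA} are holomorphic in $\Pi$ and satisfy \eqref{System} there, and $|e^w|\le|y|^{-2}e^{1-\sqrt R}$. By Cauchy's estimates, $Y(y)\to-c_1$ as $y\to+\infty$, and $e^{iy}A(y)$ grows at most polynomially on the half-line $y=y_1-is$, $s\ge0$. Since $|e^{-iy}|=e^{-s}$ there, $A$ tends to $0$ along this half-line. We conclude by integrating the first equation of \eqref{System} on $[y_1,\infty)$ and the second one on the half-line.
\end{proof}

\medskip

We now come to the layer. We fix $\varepsilon=1/10$, we set $\ell=R^\varepsilon$, and we let
$$(\nu,z)\in\mathcal P=[R^{-\varepsilon},\nu_0]\times[R,2R].$$
Here $\nu_0\le1/10$ is a small constant, and $R$ is large depending on $\nu_0$. \emph{The implicit constants do not depend on $\nu_0$.} For $|\zeta|\le\ell$, we make the change of variables
\begin{equation}\label{Inner}
y=z+\frac\zeta\nu,\qquad w=2\log(\nu z)+\omega(\zeta),\qquad Y=\nu z^2\eta(\zeta),\qquad Ae^{iy}=\nu z^q\beta(\zeta).
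\end{equation}
Then \eqref{wprime} and \eqref{System} become
\begin{equation}\label{InnerSys}
\omega'=a_1\eta+a_2+a_3\Im\beta,\qquad\eta'=-e^\omega,\qquad\beta'=\frac i\nu\beta+a_4e^\omega,
\end{equation}
where
$$a_1=\frac{z^2}{y^q}\Im Q_{q-2}(y),\quad a_2=-\frac{2}{\nu y^q}\Im Q_{q-1}(y),\quad a_3=\frac{z^q}{y^q},\quad a_4=\frac{Q_{q-2}(y)}{z^{q-2}}.$$
Since $|y-z|\le R^{2\varepsilon}$, it follows from \eqref{Qk} and Cauchy's estimates that
\begin{equation}\label{Coeff}
(a_1,a_2,a_3,a_4)=(1,0,1,i)+O(R^{2\varepsilon-1}),\qquad|\partial_\zeta^ja_k|\lesssim_jR^{\varepsilon-1}\quad(j\ge1).
\end{equation}
Integrating the last two equations in \eqref{InnerSys} from $-\ell$, we see that the initial value problem for \eqref{InnerSys} is equivalent to
\begin{equation}\label{InnerVolt}
\omega(\zeta)=g(\zeta)-\int_{-\ell}^\zeta G(\zeta,s)e^{\omega(s)}ds,
\end{equation}
where
\begin{equation}\label{DefgG}
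\begin{split}
g(\zeta)&=\omega(-\ell)+\int_{-\ell}^\zeta\left(a_1\eta(-\ell)+a_2+a_3\Im\big(e^{i(\sigma+\ell)/\nu}\beta(-\ell)\big)\right)d\sigma,\\
G(\zeta,s)&=\int_s^\zeta\left(a_1(\sigma)-a_3(\sigma)\Im\big(a_4(s)e^{i(\sigma-s)/\nu}\big)\right)d\sigma.
\end{split}
\end{equation}
We regard \eqref{InnerVolt} as the restriction to $[-\ell,\ell]$ of an equation of the form \eqref{Volt}. To this end, we set $g(\zeta)=\zeta$ for $|\zeta|>\ell$, $G=0$ for $s<-\ell$, and $G=G_0$ when $s\ge-\ell$ and $\zeta>\ell$. By \eqref{Coeff}, $G=G_\nu+O(R^{3\varepsilon-1})$ for $-\ell\le s\le\zeta\le\ell$. Taking the weights into account, and recalling that $\ell^{-1}\le\nu$, we get
\begin{equation}\label{Gclose}
\|G-G_\nu\|_{\mathcal K}\lesssim\ell^{-1},\qquad\|G-G_0\|_{\mathcal K}\lesssim\nu.
\end{equation}

We first consider a layer which no oscillation enters. Let $(\omega^0,\eta^0,\beta^0)$ be the solution of \eqref{InnerSys} with
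$$\omega^0(-\ell)=\int_0^{-\ell}(a_1+a_2)d\sigma,\qquad\eta^0(-\ell)=1,\qquad\beta^0(-\ell)=0.$$
The corresponding function $g$ is $g^0(\zeta)=\int_0^\zeta(a_1+a_2)d\sigma$ on $[-\ell,\ell]$, and $\|g^0-\zeta\|_{\mathcal Y}\lesssim R^{2\varepsilon-1}$. If $\nu_0$ is small, Lemma \ref{VoltLem} applies with base point $(\Omega_0,\zeta,G_0)$. By uniqueness for \eqref{InnerSys}, the function $\omega^0$ exists on $[-\ell,\ell]$ and coincides there with $\omega[g^0,G]$. In particular, by \eqref{Omega0},
\begin{equation}\label{Decay}
e^{\omega^0(\zeta)}\lesssim e^{-|\zeta|/2}.
\end{equation}
We measure the oscillation emitted by this layer by
\begin{equation}\label{DefB}
B(\nu,z)=\frac{z^{q-2}}{Q_{q-2}(0)}\int_{-\ell}^\ell e^{-is/\nu}a_4(s)e^{\omega^0(s)}ds.
\end{equation}

\begin{proposition}\label{Emitted}
There are arbitrarily small values of $\nu_0$ for which the following holds when $R$ is large.
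\begin{enumerate}
\item[(i)] $|B(\nu,z)|\le1/4$ if $(\nu,z)\in\mathcal P$ and $\nu\le2R^{-\varepsilon}$.
\item[(ii)] $|B(\nu_0,z)|\ge3$ for all $z\in[R,2R]$.
\item[(iii)] $B$ extends to a holomorphic function of size $O(R^{q-2})$ on the set of complex $(\nu,z)$ such that $\nu$ is within $R^{-3\varepsilon}$ of $[R^{-\varepsilon},\nu_0]$ and $z$ is within $R/2$ of $[R,2R]$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) We claim that $|\partial_\zeta^j\omega^0|\lesssim_j1$ on $[-\ell,\ell]$ for all $j\ge1$. Let $j\ge0$, and assume this for the orders $1,\dots,j$. Let $F=a_4e^{\omega^0}$. By \eqref{Coeff} and \eqref{Decay},
\begin{equation}\label{Fder}
|\partial_\zeta^kF|+|\partial_\zeta^ke^{\omega^0}|\lesssim_je^{-|\zeta|/2}\qquad\text{for }0\le k\le j.
\end{equation}
For these $k$, $\partial_\zeta^k\eta^0$ is therefore bounded. The function $\beta_k=\partial_\zeta^k\beta^0$ satisfies
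$$\beta_k'=\frac i\nu\beta_k+\partial_\zeta^kF,\qquad\beta_k(-\ell)=\sum_{0\le r<k}\Big(\frac i\nu\Big)^{k-1-r}\partial_\zeta^rF(-\ell).$$
Its initial value is negligible and its source term is bounded in $L^1$, so it is bounded as well. Differentiating the first equation of \eqref{InnerSys} $j$ times, we obtain the claim at order $j+1$.

Thus \eqref{Fder} holds for all $j$. After $N$ integrations by parts in \eqref{DefB}, we find that $|B|\lesssim_NR^{q-2}(\nu^N+e^{-\ell/2})$. Taking $N\varepsilon>q-2$ gives (i).

(ii) By Proposition \ref{Model} in the appendix, equation \eqref{Volt} with $g=\zeta$ and $G=G_\nu$ has a solution $\Omega_\nu$ to which Lemma \ref{VoltLem} applies, and there are arbitrarily small $\nu_0$ such that
$$S(\nu_0)=\int_{\mathbb R}e^{-is/\nu_0}e^{\Omega_{\nu_0}(s)}ds\ne0.$$
For $\nu=\nu_0$, \eqref{Gclose} shows that $(g^0,G)\to(\zeta,G_{\nu_0})$ in $\mathcal Y\times\mathcal K$ as $R\to\infty$, uniformly in $z$. We apply Lemma \ref{VoltLem} with base point $(\Omega_{\nu_0},\zeta,G_{\nu_0})$. The solution it provides again coincides with $\omega^0$ on $[-\ell,\ell]$. Hence the integral in \eqref{DefB} tends to $iS(\nu_0)$, uniformly in $z$. Since $q>2$, this proves (ii).

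(iii) In the definitions of $a_1$, $a_2$ and $G$, we replace each imaginary part $\Im\Phi(\nu,z)$ by its holomorphic extension $\frac1{2i}\big(\Phi(\nu,z)-\overline{\Phi(\bar\nu,\bar z)}\big)$. In the domain under consideration, $|y-z|\lesssim R^{2\varepsilon}$ and $\Re y\ge R/3$, so that the first estimate in \eqref{Coeff} remains valid. Moreover $|\Im(1/\nu)|\lesssim R^{-\varepsilon}=\ell^{-1}$, so that $e^{\pm i\sigma/\nu}$ is bounded for $|\sigma|\le2\ell$. Thus $(g^0,G)$ is a holomorphic function of $(\nu,z)$ with values in $\mathcal Y\times\mathcal K$, which stays within $O(\nu_0)$ of $(\zeta,G_0)$. By Lemma \ref{VoltLem}, $\omega^0$ extends holomorphically, with $|e^{\omega^0}|\lesssim e^{-|\zeta|/2}$. The conclusion follows from \eqref{DefB}.
\end{proof}

To each $(\nu,z)\in\mathcal P$, we now associate initial data $(w_0,K)$ in \eqref{Init} by the conditions
\begin{equation}\label{Data}
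K=\nu z^2,\qquad w_L(z)=2\log(\nu z).
\end{equation}
They depend continuously on $(\nu,z)$. Note that $R^{2-\varepsilon}\le K\le R^2$, and that $|A_0|$ is comparable to $K$ by \eqref{A0}. The next proposition says that the oscillation coming from the origin and the emitted one simply add up.

\begin{proposition}\label{Crossing}
Let $(\nu,z)\in\mathcal P$ be such that $|B(\nu,z)|\le2$, and let $w$ be the solution of Lemma \ref{Interior} with $b=0$ and data \eqref{Data}. Then
\begin{equation}\label{CrossRes}
\begin{split}
&A(y_1)/A_0=1-B(\nu,z)e^{-iz}+O(\nu_0),\qquad Y(y_1)=-K(1+O(\nu_0)),\\
&w(y_1)=(1+o(1))\,Y(y_1)\left(z^{-1}-y_1^{-1}\right).
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Let $y_\pm=z\pm\ell/\nu$. We follow the solution through three regions.

Since $K\ge R^{2-\varepsilon}$, \eqref{Mono} gives $w_L'\gtrsim K\langle y\rangle^{-2}\gtrsim\nu$ on $[0,z]$. By \eqref{Compare} and \eqref{Data}, we get $w\le w_L\le2\log z-c\ell$ on $[0,y_-]$ for some $c>0$. Hence $e^w$ is negligible on $[0,y_-]$. By \eqref{System} and \eqref{Compare}, so are $Y-K$, $A-A_0$ and $w-w_L$.

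On $[y_-,y_+]$, we use the variables \eqref{Inner}. Let
\begin{equation}\label{beta0}
\beta_*=\frac{A_0e^{iz}}{\nu z^q}=-Q_{q-2}(0)z^{2-q}e^{iz}\left(1+O(R^{-1})\right).
\end{equation}
Up to negligible errors, $\eta(-\ell)=1$ and $\beta(-\ell)=\beta_*e^{-i\ell/\nu}$. Recall that $w_L$ satisfies \eqref{wprime} with $(Y,A)=(K,A_0)$. It follows that the function $g$ in \eqref{DefgG} differs by a negligible amount from
$$w_L(z+\zeta/\nu)-w_L(z)=g^0(\zeta)+\int_0^\zeta a_3\Im\big(\beta_*e^{i\sigma/\nu}\big)d\sigma.$$
An integration by parts and \eqref{Coeff} give $\|g-g^0\|_{\mathcal Y}\lesssim\nu|\beta_*|$. By the Lipschitz bound in Lemma \ref{VoltLem} and by \eqref{Gclose}, we have on $[-\ell,\ell]$
\begin{equation}\label{LipEst}
|\omega-\Omega_0|\lesssim\nu\langle\zeta\rangle,\qquad|e^\omega-e^{\omega^0}|\lesssim\nu|\beta_*|\langle\zeta\rangle e^{-|\zeta|/2}.
\end{equation}
We integrate the last equation of \eqref{InnerSys}, and use \eqref{LipEst}, \eqref{beta0} and \eqref{DefB}. This gives
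$$\frac{A(y_+)}{A_0}=\frac{\beta(\ell)e^{-i\ell/\nu}}{\beta_*}=1+\frac1{\beta_*}\int_{-\ell}^\ell e^{-is/\nu}a_4e^{\omega^0}ds+O(\nu)=1-Be^{-iz}+O(\nu).$$
Similarly, \eqref{Omega0} and \eqref{LipEst} give $Y(y_+)/K=\eta(\ell)=-1+O(\nu)$, as well as $|w(y_+)|\lesssim\ell$ and $w(y_+)\le-\ell/3$.

Finally, on $[y_+,y_1]$, as long as $w\le-\ell/4$, the variations of $Y$ and $A$ are negligible. In particular $|A|\lesssim K$, and \eqref{wprime} and \eqref{Qk} give
$$w'(y)=Y(y_+)y^{-2}\left(1+O(R^{\varepsilon-1})+O(R^{2-q})\right)<0.$$
By continuity, this holds on the whole of $[y_+,y_1]$. Integrating, and observing that $\ell=o(K/R)$, we obtain \eqref{CrossRes}.
\end{proof}

\section{Proof of Theorems \ref{MainThm} and \ref{Thm2}}\label{Proofs}

We first match the solutions of Lemmas \ref{Interior} and \ref{Exterior} at $y_1$. In view of \eqref{CrossRes}, we look for a region where $|B|$ crosses the value $1$ and where the phase of $B$ is under control.

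\begin{proof}[Proof of Theorem \ref{Thm2}]
Let $\nu_0$ be as in Proposition \ref{Emitted}, and let $\nu_2$ be the smallest $\nu\ge R^{-\varepsilon}$ such that
$$\max_{R\le z\le2R}|B(\nu,z)|=2.$$
By (i) and (ii), it exists and $2R^{-\varepsilon}<\nu_2<\nu_0$. Let $z_*$ be a point where the maximum is attained for $\nu=\nu_2$. On $[R^{-\varepsilon},\nu_2]\times[R,2R]$ we have $|B|\le2$. By (iii) and Lemma \ref{Interp}, applied in each variable, we get on this rectangle
\begin{equation}\label{Slow}
|\partial_\nu B|\lesssim R^{4\varepsilon},\qquad|\partial_zB|\lesssim R^{\varepsilon-1}.
\end{equation}
Let $\nu_1$ be the largest $\nu<\nu_2$ such that $|B(\nu,z_*)|=1/2$. On $[\nu_1,\nu_2]$, we can write
$$B(\nu,z_*)=\varrho(\nu)e^{i\vartheta(\nu)},\qquad\tfrac12=\varrho(\nu_1)\le\varrho(\nu)\le\varrho(\nu_2)=2,$$
with $\vartheta$ continuous. By \eqref{Slow}, the range of $\vartheta$ has length $O(R^{4\varepsilon})$. After adding a multiple of $2\pi$ to $\vartheta$, we may therefore assume that all the numbers
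\begin{equation}\label{Defz}
z=\vartheta(\nu)+\phi,\qquad\nu_1\le\nu\le\nu_2,\quad|\phi|\le\pi/4,
\end{equation}
belong to $[R,2R]$ and are within $O(R^{4\varepsilon})$ of $z_*$. Using \eqref{Slow} again, we find
\begin{equation}\label{Phase}
B(\nu,z)e^{-iz}=\varrho(\nu)e^{-i\phi}+O(R^{-1/2}).
\end{equation}

We consider the box
$$(\nu,\phi,\sigma_0,\sigma_1)\in\mathcal Q=[\nu_1,\nu_2]\times[-\pi/4,\pi/4]\times[-1,1]^2.$$
Let $w^{in}_b$ be the solution of Lemma \ref{Interior} with data given by \eqref{Data} and \eqref{Defz}, and let $Y^{in}_b$ and $A^{in}_b$ be the associated functions \eqref{DefYA}. We set
$$c_1=-Y^{in}_0(y_1)+\sigma_1,\qquad c_0=w^{in}_0(y_1)+2\log y_1-c_1/y_1+\sigma_0.$$
Proposition \ref{Crossing} shows that $K/2\le c_1\le2K$ and $c_0=-(1+o(1))c_1/z$. Since $\nu_0\le1/10$, it follows that $c_1\le R^2$, $|c_0|\le R$ and
$$c_0+\frac{c_1}{4R}\le-\frac{c_1}{5R}\le-\sqrt R.$$
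Thus $(c_0,c_1)\in\mathcal C$. Let $w^{ex}_b$ be the corresponding solution of Lemma \ref{Exterior}. For $b$ small, we define $\Phi_b:\mathcal Q\to\mathbb C\times\mathbb R^2=\mathbb R^4$ by
$$\Phi_b=\left(\frac{A^{in}_b-A^{ex}_b}{A_0},\ w^{ex}_b-w^{in}_b,\ Y^{in}_b-Y^{ex}_b\right)\Big|_{y=y_1},$$
where $A_0$ is the number \eqref{A0}. This map is jointly continuous in $b$ and in the point of $\mathcal Q$. By Lemma \ref{Exterior}, \eqref{CrossRes} and \eqref{Phase},
$$\Phi_0=\left(1-\varrho(\nu)\cos\phi,\ \varrho(\nu)\sin\phi,\ \sigma_0,\ \sigma_1\right)+O(\nu_0).$$
The first component of the main term is at least $1/2$ for $\nu=\nu_1$, and at most $1-\sqrt2$ for $\nu=\nu_2$. For $\phi=\pm\pi/4$, the second one has the sign of $\phi$ and modulus at least $\sqrt2/4$. The last two are equal to $\pm1$ on the corresponding faces.

We fix $\nu_0$, and then $R$, so that the error term is at most $1/4$. Then $\Phi_0$ satisfies the assumptions of the Poincar\'e--Miranda theorem, and so does $\Phi_b$ for all sufficiently small $b>0$. At a zero of $\Phi_b$, the functions $w_b^{in}$ and $w_b^{ex}$ agree at $y_1$ together with their first three derivatives. They define a smooth solution of \eqref{wODE} on $[0,\infty)$.

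The function $U$ given by \eqref{Uw} is positive on $[0,y_1]$ by Lemma \ref{Interior}. For $y\ge y_1$, it is equal to $(b/2)^{b/2}y^{-b}(1+bv/2)$, where $v$ is holomorphic and bounded by $2R$ in $\Pi$. Hence $U$ is positive if $bR<1$, and Cauchy's estimates give \eqref{Symbol}.

Finally, $q(q-1)w'(0)=K$ lies in $[R^{2-\varepsilon},R^2]$. Using $N$ values of $R$ for which these intervals are disjoint, we get $N$ distinct profiles for all small $b$.
\end{proof}

The proof includes the case $b=0$. It therefore also provides smooth solutions $u=-2\log|t|+w(|x|^2/(4|t|))$, $t<0$, of the equation $u_{tt}+\Delta^2u+e^u=0$ for every $n\ge5$.

\medskip

The solution $u_*$ in \eqref{ustar} has infinite energy, and it solves the equation with $m=0$. It remains to localize it and to restore the mass. We fix $p\ge2n$ and a profile $U$ given by Theorem \ref{Thm2}. From now on, constants may depend on $p$ and $U$. We let $X_0$ and $X_1$ be the completions of the real space $C_c^\infty(\mathbb R^n)$ for the norms
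$$\|f\|_{X_0}=\|f\|_{L^\infty}+\|\nabla^nf\|_{L^2},\qquad\|f\|_{X_1}=\|f\|_{X_0}+\|\nabla^{n+2}f\|_{L^2},$$
and we set $\mathcal X=X_1\times X_0$. This space contains $H^{n+2}\times H^n$. We need four of its properties.

First, the group
$$\mathcal W(t)=\begin{pmatrix}\cos t\Delta&\Delta^{-1}\sin t\Delta\\-\Delta\sin t\Delta&\cos t\Delta\end{pmatrix}$$
is bounded on $\mathcal X$, uniformly for $|t|\le1$. Indeed, let $P$ be a smooth compactly supported Fourier multiplier equal to $1$ near the origin. The entries of $\mathcal W(t)P$ are convolutions with Schwartz functions, so they map $X_0$ into $X_1$. On the other hand, $1-P$ maps $\mathcal X$ into $H^{n+2}\times H^n$, where $\mathcal W(t)$ is bounded. By density, $\mathcal W$ is strongly continuous on $\mathcal X$.

Second, $X_0$ is an algebra by \eqref{Moser}. The function $F(u)=|u|^{p-1}u$ is of class $C^{n+2}$. Taylor's formula and \eqref{Moser}, applied to $F$, $F'$ and $F''$, show that $F$ and $F'$ map $X_0$ to itself and are Lipschitz on bounded sets, and that $F$ is $C^1$ on $X_0$. Consequently, the integral equation
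\begin{equation}\label{Duhamel}
\bar u(t)=\mathcal W(t+1)\bar u(-1)-\int_{-1}^t\mathcal W(t-s)\big(0,\mu u(s)+F(u(s))\big)ds,
\end{equation}
which is \eqref{Beam} with mass $\mu\in\mathbb R$, is locally well-posed in $\mathcal X$. Near a solution defined on a compact interval, the flow is defined on the same interval and is $C^1$ with respect to $(\bar u(-1),\mu)$. By \eqref{Symbol}, the derivatives of order $j$ of both components of $\bar u_*(-1)$ are $O(\langle x\rangle^{-2b-j})$. Using cut-off functions, we see that $\bar u_*\in C([-1,0),\mathcal X)$, and $\bar u_*$ solves \eqref{Duhamel} with $\mu=0$.

Third, multiplication by an element of $X_0$ is compact from $X_1$ to $X_0$. For an element of $C^\infty_c$, this is Rellich's theorem, and the general case follows by density.

Fourth, for $0<\theta\le1$, the scaling operator
$$\mathcal S_\theta(f,g)=\left(\theta^bf(\sqrt\theta\,\cdot),\ \theta^{b+1}g(\sqrt\theta\,\cdot)\right)$$
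has norm at most $\theta^b$ on $\mathcal X$. If $\bar u$ is a solution with mass $\mu$, then $t\mapsto\mathcal S_\theta\bar u(\theta t)$ is a solution with mass $\theta^2\mu$. This transformation leaves $\bar u_*$ invariant.

\begin{proposition}\label{Stability}
There exist $\delta,\gamma>0$, a finite-dimensional space $\mathcal F\subset C^\infty_c\times C^\infty_c$, and a Lipschitz map $e$ from $\{(h,\mu)\in\mathcal X\times\mathbb R:\|h\|_{\mathcal X}+|\mu|<\delta\}$ to $\mathcal F$, with $e(0,0)=0$, such that the solution of \eqref{Duhamel} with
$$\bar u(-1)=\bar u_*(-1)+h+e(h,\mu)$$
exists on $[-1,0)$ and satisfies
\begin{equation}\label{Conv}
\|\mathcal S_{|t|}\bar u(t)-\bar u_*(-1)\|_{\mathcal X}\lesssim|t|^\gamma.
\end{equation}
\end{proposition}

\begin{proof}
We fix $\theta\le1/2$ so small that $\|\mathcal S_\theta\mathcal W(1-\theta)\|\le1/4$. The map
$$\mathcal R(\bar u(-1),\mu)=\left(\mathcal S_\theta\bar u(-\theta),\theta^2\mu\right)$$
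is $C^1$ near its fixed point $\mathbf u_*=(\bar u_*(-1),0)$ in $\mathcal X\times\mathbb R$. We write
$$\mathcal R(\mathbf u_*+\xi)=\mathbf u_*+\mathcal T\xi+\mathcal N(\xi),$$
where $\mathcal T$ is linear, $\mathcal N(0)=0$, and the Lipschitz constant of $\mathcal N$ on the ball of radius $r$ tends to $0$ with $r$.

By \eqref{Duhamel}, $\mathcal T$ is the sum of three operators. The first is $\operatorname{diag}(\mathcal S_\theta\mathcal W(1-\theta),\theta^2)$, of norm at most $1/4$. The second accounts for the derivative of $\bar u$ in $\mu$ and has rank at most one. The third is
$$\bar h(-1)\longmapsto-\mathcal S_\theta\int_{-1}^{-\theta}\mathcal W(-\theta-s)\big(0,F'(u_*(s))h(s)\big)ds,$$
where $\bar h$ solves the linearized equation. The map $s\mapsto F'(u_*(s))\in X_0$ is continuous and $\mathcal W$ is strongly continuous. Hence, by the third property above, the integrand stays in a fixed compact set when $\|\bar h(-1)\|_{\mathcal X}\le1$. This operator is therefore compact.

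It follows that there is $\kappa\in(1/4,1/2)$ such that $\mathcal T$ has no spectrum on the circle of radius $\kappa$. Let $P_s$ and $P_u$ be the spectral projections associated with the inside and the outside of this circle. They are real, $P_u$ has finite rank, and there are $\kappa_-<\kappa<\kappa_+$ such that
$$\|\mathcal T^jP_s\|\lesssim\kappa_-^j,\qquad\|\mathcal T^{-j}P_u\|\lesssim\kappa_+^{-j}\qquad(j\ge0).$$
For small $\alpha$ in the range of $P_s$, the contraction principle for the norm $\sup_{j\ge0}\kappa^{-j}\|\xi_j\|$ gives a small solution of
$$\xi_j=\mathcal T^j\alpha+\sum_{0\le k<j}\mathcal T^{j-1-k}P_s\mathcal N(\xi_k)-\sum_{k\ge j}\mathcal T^{j-1-k}P_u\mathcal N(\xi_k).$$
Then $\mathbf u_*+\xi_j=\mathcal R^j(\mathbf u_*+\xi_0)$ and $\|\xi_j\|\lesssim\kappa^j\|\alpha\|$. Moreover $\xi_0=\alpha+\psi(\alpha)$, where $\psi$ takes its values in the range of $P_u$, $\psi(0)=0$, and the Lipschitz constant of $\psi$ on the ball of radius $r$ tends to $0$ with $r$.

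The operator $\mathcal T$ multiplies the last coordinate by $\theta^2<\kappa$. Writing $\xi=\mathcal T^j\mathcal T^{-j}\xi$ for $\xi$ in the range of $P_u$, and letting $j\to\infty$, we see that this range is contained in $\mathcal X\times\{0\}$. Approximating a basis of it, we find a subspace $\mathcal F$ of $C_c^\infty\times C_c^\infty$, identified with $\mathcal F\times\{0\}$, on which $P_u$ is an isomorphism onto the range of $P_u$. For small $\xi=(h,\mu)$, the equation
$$e=(P_u|_{\mathcal F})^{-1}\big(\psi(P_s(\xi+e))-P_u\xi\big)$$
has a unique small solution $e\in\mathcal F$, again by contraction. It is Lipschitz in $\xi$ and vanishes for $\xi=0$.

By construction, $\xi+e$ is of the form $\alpha+\psi(\alpha)$. Hence the solution exists up to the time $-\theta^j$ for all $j$, and
$$\|\mathcal S_{\theta^j}\bar u(-\theta^j)-\bar u_*(-1)\|_{\mathcal X}+\theta^{2j}|\mu|\lesssim\kappa^j.$$
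The flow on $[-1,-\theta]$ is Lipschitz near $\mathbf u_*$. Applying this to the solutions $\mathcal S_{\theta^j}\bar u(\theta^j\,\cdot)$, we obtain \eqref{Conv}, with $\gamma$ defined by $\theta^\gamma=\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Let $p_0\ge2n$ be such that Theorem \ref{Thm2} applies for $p\ge p_0$, and let $\mathcal U(x)=U(|x|^2/4)$. By density, we can fix $h$ such that $\|h\|_{\mathcal X}<\delta/2$ and $\bar u_*(-1)+h\in C_c^\infty\times C_c^\infty$. Let $T$ be so small that $\mu=mT^2<\delta/2$, and let $\tilde u$ be the solution given by Proposition \ref{Stability}. Then
$$u(t,x)=T^{-b}\,\tilde u\Big(\frac tT-1,\frac x{\sqrt T}\Big)$$
solves \eqref{Beam} on $[0,T)$, its initial data are in $C_c^\infty$, and \eqref{Conv} implies \eqref{Rate}.

The data of $\tilde u$ stay in a bounded subset of a fixed finite-dimensional subspace of $C_c^\infty\times C_c^\infty$. Hence the data of $u$ are supported in a ball of radius $O(\sqrt T)$, and their energy is $O(T^{n/2-2-2b})$. This exponent is positive, since $p\ge2n>(n+4)/(n-4)$.

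Finally, by \eqref{Moser}, equation \eqref{Beam} is locally well-posed in $H^{k+2}\times H^k$ for $k=n$, and for every integer $k\ge n$ if $p$ is an odd integer. By \eqref{Moser} and Gronwall's inequality, the solution remains in this space as long as it is bounded in $L^\infty$. By uniqueness in $\mathcal X$, it coincides with $u$, and it therefore exists on $[0,T)$. As $H^{n+2}\subset C^4$ for $n\ge5$, $u$ is a classical solution, and it is smooth when $p$ is an odd integer.
\end{proof}

\section{Appendix}

We prove here the result on the limiting layer which was used in Proposition \ref{Emitted}. For small $\nu$, the emitted wave is too small to be seen in any expansion in powers of $\nu$. We detect it for large $\nu$, and we come back to small $\nu$ by analytic continuation.

\begin{proposition}\label{Model}
For every $\nu>0$, equation \eqref{Volt} with $g(\zeta)=\zeta$ and $G=G_\nu$ has a unique real solution $\Omega_\nu$. It belongs to $\mathcal Y$ and satisfies $\Omega_\nu(\zeta)\le C_\nu-c_\nu|\zeta|$ for some $C_\nu,c_\nu>0$. The function
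$$S(\nu)=\int_{\mathbb R}e^{-is/\nu}e^{\Omega_\nu(s)}ds$$
is real-analytic on $(0,\infty)$, and its zeros are isolated.
\end{proposition}

\begin{proof}
We set $W(x)=\Omega_\nu(\nu x)+2\log\nu$ and $k(x)=x-\sin x$. The equation becomes
\begin{equation}\label{Weq}
W(x)=g_\nu(x)-\int_{-\infty}^xk(x-s)e^{W(s)}ds,\qquad g_\nu(x)=\nu x+2\log\nu,
\end{equation}
and $\nu S(\nu)=\int e^{-ix}e^{W}dx$. The function $k$ is nonnegative and nondecreasing on $[0,\infty)$. Hence all real solutions, and all Picard iterates starting from $g_\nu$, lie below $g_\nu$. For two such functions and for $s\le x\le x_0$, we have
$$k(x-s)\big|e^{W(s)}-e^{\tilde W(s)}\big|\le k(x_0-s)e^{g_\nu(s)}|W(s)-\tilde W(s)|,$$
and $k(x_0-s)e^{g_\nu(s)}$ is integrable on $(-\infty,x_0]$. The usual iteration for Volterra equations gives existence and uniqueness on every half-line $(-\infty,x_0]$, and hence on $\mathbb R$.

We claim that $\int_{\mathbb R}e^Wdx>\nu$. Otherwise, since $k(x)\le x+1$,
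$$W(x)\ge g_\nu(x)-\int_{-\infty}^x(x-s)e^{W(s)}ds-\nu,$$
and the right-hand side is nondecreasing. Then $W$ is bounded below on $[0,\infty)$, which contradicts the integrability of $e^W$. We can thus choose $x_1$ such that $M=\int_{-\infty}^{x_1}e^Wdx>\nu$. For $x\ge x_1$, since $k\ge0$ and $k(x)\ge x-1$,
$$W(x)\le g_\nu(x)-\int_{-\infty}^{x_1}(x-s-1)e^{W(s)}ds=C_\nu-(M-\nu)x.$$
Together with $W\le g_\nu$, this gives the upper bound, and \eqref{Weq} then shows that $W\in\mathcal Y$.

In \eqref{Weq}, the kernel does not depend on $\nu$, and $g_\nu\in\mathcal Y$ is analytic in $\nu$. By Lemma \ref{VoltLem} and uniqueness, $W$ is an analytic function of $\nu$, and so is $S$.

It remains to show that $S(\nu)\ne0$ for large $\nu$. The function $Z(\xi)=\Omega_\nu(\xi+2\log\nu)-2\log\nu$ solves
$$Z(\xi)=\xi-\int_{-\infty}^\xi k_\nu(\xi-s)e^{Z(s)}ds,\qquad k_\nu(s)=\nu^3k(s/\nu),$$
and $\min(s^3,\nu^2s)\lesssim k_\nu(s)\le s^3/6$ for $s\ge0$. From $Z(\xi)\le\xi$, we deduce that $Z(\xi)\ge\xi-e^\xi$. Consequently,
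$$\int_{-\infty}^0e^Zd\xi\ge1-e^{-1}>\frac12.$$
Since $k_\nu$ is nondecreasing, it follows that $Z(\xi)\le\xi-k_\nu(\xi)/2$ for $\xi\ge0$. Therefore $e^{Z(\xi)}\lesssim e^{-|\xi|}$ on $\mathbb R$, uniformly for large $\nu$, and
$$\nu^{-2}|S(\nu)|=\left|\int_{\mathbb R}e^{-i\xi/\nu}e^{Z(\xi)}d\xi\right|\ge\frac12-O(\nu^{-1}).$$
Thus $S$ does not vanish identically, and its zeros are isolated.
\end{proof}

\end{document}
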